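\documentclass[11pt,letterpaper,dvipsnames]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode}
\usepackage{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,allcolors=MidnightBlue]{hyperref}
\usepackage[capitalise,nameinlink,noabbrev]{cleveref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Claim,sibling=theorem]{claim}
\declaretheorem[name=Definition,sibling=theorem]{definition}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Question]{question}
\crefname{claim}{Claim}{Claims}
\crefname{question}{Question}{Questions}

\newcommand{\D}{\textup{\textsf{D}}}
\newcommand{\ZO}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TOP}{\textup{\textsc{Top}}}
\newcommand{\PAIR}{\textup{\textsc{Pair}}}
\newcommand{\spar}{\mathrm{spar}}
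\newcommand{\load}{\mathrm{load}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\mbox{}\vspace{10mm}
\begin{center}
{\huge Direct Sums Fail for\\[2mm] Deterministic Parity Decision Trees}\\[1cm]
{\large Claude. Autonomous unpublished manuscript}
\end{center}
\vspace{1em}

\begin{abstract}\noindent
Let $\D(f)$ be the deterministic parity decision tree complexity of $f$. We construct total boolean functions for which $k$ independent instances can be solved with $k\cdot\tilde O(\sqrt{\D(f)})$ parity queries once $k$ is large enough. This answers a question of Besselman, G\"o\"os, Guo, Maystre and Yuan (CCC 2025), and it matches their lower bound of $k\sqrt{\D(f)}$ up to logarithmic factors. For partial functions we show that (1) the cost per instance can be exponentially smaller than $\D(f)$; and (2) two instances can be solved for essentially the price of one.
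\end{abstract}

\vspace{2em}
\setcounter{tocdepth}{1}
\tableofcontents
\thispagestyle{empty}
\setcounter{page}{0}
\newpage

\section{Introduction}
Suppose we hold an optimal algorithm for some problem and receive $k$ unrelated inputs at once.
\begin{center}
\textit{Can we do much better than running the algorithm $k$ times?}
\end{center}
A \emph{direct sum} theorem says that we cannot. For deterministic decision trees the theorem is true and elementary, since an adversary can treat each copy separately. This argument breaks when queries are \emph{parities} of input bits: one query may touch every copy, and the adversary must answer for all of them with a single bit. We show that algorithms can exploit this, and we determine how much they can gain on total functions.

\paragraph{Parity decision trees.}
A parity decision tree accesses an input $x\in\ZO^n=\F_2^n$ by adaptively evaluating $\F_2$-linear functionals of $x$. All trees in this paper are deterministic. We write $\D(f)$ for the least depth of a parity tree that computes $f$, and $f^k$ for the function $(x^1,\dots,x^k)\mapsto(f(x^1),\dots,f(x^k))$. If $f$ is partial, every $x^i$ is promised to lie in its domain. Logarithms are in base~$2$.

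\bigskip\noindent
Besselman, G\"o\"os, Guo, Maystre and Yuan~\cite{BGGMY25} began the study of direct sums in this model. They singled out the deterministic case as an open problem.
\begin{question}[{\cite[\S1.4]{BGGMY25}}]\label{q:main}
Is $\D(f^k)\geq\Omega(k)\cdot\D(f)$ for every total boolean function $f$?
\end{question}
Building on \cite{ZS10,TWXZ13}, they proved two weaker bounds, valid for all total $f$ and all $k$:
\begin{equation}\label{eq:known}
\D(f^k)\geq k\cdot\D(f)^{1/2}\qquad\text{and}\qquad \D(f^k)\geq k\cdot\D(f)/\log\spar(f).
\end{equation}
Here $\spar(f)$ is the number of non-zero Fourier coefficients of $f$. We answer \cref{q:main} in the negative and show that both bounds in \eqref{eq:known} are essentially tight (\cref{sec:first}). For partial functions we obtain larger gaps (\cref{sec:second}).

\subsection{First result: Total functions}\label{sec:first}

\begin{restatable}{theorem}{MainTheorem}\label{thm:main}
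For every large enough power of two $h$ there is a total boolean function $f$ on $O(h^3\log h)$ bits such that
\[
\D(f)\geq\Omega(h^2/\log^4h)\qquad\text{and}\qquad \D(f^k)\leq k\cdot O(h\log h)\quad\text{for all } k\geq h^{4h}.
\]
\end{restatable}

\begin{restatable}{corollary}{MainCorollary}\label{cor:tight}
For $f$ and $k$ as in \cref{thm:main}, the first bound in \eqref{eq:known} is tight up to a factor $O(\log^3\D(f))$ and the second up to a factor $O(\log^6\D(f))$.
\end{restatable}

Thus the largest possible gap between $\D(f)$ and the amortised cost $\lim_k\D(f^k)/k$ of a total function is quadratic, up to logarithmic factors. A tree for $f^k$ also computes any function of the $k$ output bits, so the model has no XOR lemma and no composition theorem either.

The lower bound in \cref{thm:main} needs a new argument. Bounds that come from certificate complexity, from Fourier sparsity, or by lifting from ordinary decision trees all add up over copies. None of them can exceed the amortised cost by more than a constant factor.

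\subsection{Second result: Partial functions}\label{sec:second}

\Cref{thm:main} is built around a simple promise problem $\TOP$, for which the gap is exponential.

\begin{restatable}{theorem}{TopTheorem}\label{thm:top}
For every large enough power of two $h$ there is a partial boolean function $\TOP$ on $3h$ bits such that $\D(\TOP)\geq h/2$ and $\D(\TOP^k)\leq k\cdot O(\log h)$ for all $k\geq h^{4h}$.
\end{restatable}

Both theorems use exponentially many copies. A separate construction shows that, under a promise, the direct sum already fails for $k=2$, by the largest factor that two copies allow.

\begin{restatable}{theorem}{PairTheorem}\label{thm:pair}
For every large enough $m$ there is a partial boolean function $\PAIR$ such that $\D(\PAIR)\geq m-6\log m$ and $\D(\PAIR^2)\leq m+2$.
\end{restatable}

\subsection{Related work}\label{sec:related}

\paragraph{Parity decision trees.}
The model goes back to Kushilevitz and Mansour~\cite{KM93}. The main results of~\cite{BGGMY25} are direct sum theorems for \emph{randomised} parity trees, for lower bounds that come from discrepancy or from product distributions. In the deterministic case we know of no result beyond \eqref{eq:known} that applies to all total functions, and of no earlier counterexample.

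\paragraph{Decision trees and circuits.}
Ordinary deterministic decision trees satisfy an exact direct sum theorem~\cite{Sav02,JKS10}. Through lifting~\cite{CMSS23,BK23}, this gives a direct sum for parity trees on functions composed with a suitable constant-size gadget. For boolean circuits, Uhlig~\cite{Uhl74} showed that many copies of a function of near-maximal complexity cost about as much as one.

\paragraph{Communication complexity.}
The bounds \eqref{eq:known} mirror results of Feder, Kushilevitz, Naor and Nisan~\cite{FKNN95} and of Iyer and Rao~\cite{IR24} on deterministic communication. The former paper also gives a partial function with logarithmic communication cost and constant amortised cost. For total functions, Mackenzie and Saffidine~\cite{MS25} showed that a constant fraction of the communication can be saved; see~\cite{CKMS26} for a recent account. Such protocols do not yield parity trees, because a message may be an arbitrary function of all the inputs of a player. The simulation of protocols by parity trees in~\cite{HHL18} loses a sixth power, which is more than the largest possible gap.

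\paragraph{Techniques that we borrow.}
The outer layer of our total function is a variant of the pointer function of G\"o\"os, Pitassi and Watson~\cite{GPW18} (see also~\cite{ABBLSS17}), with pointers stored in addressed cells as in cheat sheets~\cite{ABK16}. Using spare bits of a gadget to satisfy parity constraints is the idea behind stifling~\cite{CMSS23,BK23}, and our cleaning step is in the spirit of the closure operation of~\cite{EGI24}. Our load measure has the form of the rank formula for matroid union~\cite{Edm65}, and we schedule cleanings as in the logarithmic method of Bentley and Saxe~\cite{BS80}. \Cref{lem:keys} uses Karger's contraction argument~\cite{Kar93}, which Khanna, Putterman and Sudan~\cite{KPS24} extended to linear codes. The proofs of our three theorems are self-contained.

\subsection{Open question: Few copies}
Given $k$, apply \cref{thm:main} with the largest admissible $h$. This gives a total function for which solving $k$ copies together saves a factor $\Omega(\log k/(\log\log k)^6)$. We do not know whether savings can grow much faster with $k$.
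\begin{question}
Is $\D(f^k)\geq k\cdot\D(f)/\polylog(k)$ for every total boolean function $f$?
\end{question}
We also do not know whether \cref{thm:pair} has an analogue for total functions.

\section{Technical overview}\label{sec:overview}

A \emph{column} is a stack of $h$ blocks of three bits each. A block is \emph{marked} if at least two of its bits are $1$. A column is \emph{tidy} if it has exactly one marked block and everything above that block is zero. The problem $\TOP$ essentially asks for the mark of a tidy column. A mark is recognised with three queries, but finding it takes $\Omega(h)$ parity queries, because the unmarked blocks below it can cancel its contribution to a parity.

\paragraph{Warm-up: Many tidy columns.}
Take a group of $q$ columns and a level $j$. Query the syndrome of their level-$j$ blocks under a linear code of distance larger than $r$. If $q\gg hr\log q$, the cost per column is negligible even when we do this at every level. The syndrome may well be zero, but it still forces non-zero blocks to come in batches. As soon as we come across one such block, binary search finds at least $r$ others at $O(\log q)$ queries each. So we can read one column in full, see that its mark is at level $j$, and collect $r$ more columns with a non-zero block at level $j$. If these blocks are marks, they pay for the expensive read.

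The difficulty is that a collected column may have junk below its mark, and this junk can make the syndromes at lower levels useless. We avoid this by arranging the columns in a grid $[q]^h$ and using the lines in direction $j$ as the groups for level $j$. We walk through the grid in lexicographic order and ask for each syndrome as late as possible. Almost every column is then collected at the level of its mark before it has entered any syndrome at a lower level.

\paragraph{Removing the promise.}
A column that is not tidy can cost this algorithm $3h$ queries. An instance of our total function has $h$ columns, so we can afford one such column per instance. The function accepts if one of $h^3$ \emph{candidates} accepts. A candidate claims that a particular column is zero, and it points to a mark in each of the other columns. Finding a mark in every column therefore refutes all candidates. In addition, each candidate uses its own linear hash function to test that the other columns are tidy. Once we have read a single untidy column, all but $O(h)$ candidates are known to fail, and a tournament disposes of the rest.

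A linear hash can only test membership in an affine subspace. We therefore fix polynomially many subcubes of tidy columns, and let the candidate name the subcube it wants to test.

\subsection{The adversary}
To prove $\D(f)\geq\tilde\Omega(h^2)$ we must show that the $h$ columns of one instance cannot be handled together cheaply. This is a direct sum statement for the very problem whose direct sum we have just broken. The proof has to use that there are only polynomially many columns.

The adversary pretends that all columns are zero. When the queries constrain some columns too much, it \emph{spends} a few columns: it places marks in them and leaves one bit per block free below each mark. The free bits cancel the marks. They also absorb constraints, which relieves the remaining columns. We measure how constrained a column is by its \emph{load}, and prove a cleaning lemma: after any $B$ queries, spending $\tilde O(B/h)$ columns brings all other loads back to roughly their earlier values. Each cleaning weakens the guarantee a little. We schedule the cleanings like a binary counter, so that the guarantee at any time depends on only $O(\log h)$ of them.

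\section{Many copies of \texorpdfstring{$\TOP$}{Top}}\label{sec:top}
In this section we prove \cref{thm:top}, together with a version of its upper bound that works without the promise.
\TopTheorem*
From here until the end of \cref{sec:lower}, $h$ is a large enough power of two and $k_0\coloneqq h^{4h}$.

\begin{definition}
A \emph{column} is a vector $x=(x_1,\dots,x_h)\in(\F_2^3)^h$, and $x_j$ is its \emph{block} at \emph{level} $j$. A block is \emph{marked} if its Hamming weight is at least $2$. The column is \emph{tidy with top $j$} if $x_j$ is its only marked block and $x_i=0$ for all $i>j$. For such a column, $\TOP(x)\coloneqq j\bmod 2$.
\end{definition}

\begin{lemma}\label{lem:search}
There is a parity tree that takes at most $k_0$ arbitrary columns and, for each of them, either finds a marked block or \emph{rejects} the column. It rejects a column only if it has read all of its bits and the column is not tidy. On an input where it rejects $t$ columns, it makes at most $O(k_0\log h)+3ht$ queries.
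\end{lemma}

\begin{proof}[Proof of \cref{thm:top}]
For the upper bound, split the $k$ columns into $\lceil k/k_0\rceil\leq 2k/k_0$ batches and apply \cref{lem:search} to each. Under the promise no column is rejected.

For the lower bound, take a tree of depth $d<h/2$ and follow the path on which all answers are~$0$. Let $\phi$ be the linear map that lists the queries on this path, so that the inputs reaching the leaf form $\ker\phi$. Scan the levels $j=1,\dots,h$ while maintaining a subspace $U$, initially $\{0\}$. If $\phi$ maps one of the three unit vectors at level $j$ outside $U$, select one such vector, extend $U$ by its image, and call $j$ \emph{used}. At most $d$ levels are used.

Let $j$ be unused, and let $v$ be the column with $111$ at level $j$ and zeros elsewhere. Then $\phi(v)=\phi(v')$, where $v'$ is a sum of selected unit vectors at distinct levels below $j$. Hence $v+v'$ is tidy with top $j$ and lies in $\ker\phi$. As $d<h/2$, there are unused levels of both parities, and so the tree errs.
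\end{proof}

The proof of \cref{lem:search} has three steps.

\subsection{Step 1: The algorithm}
Let $q\coloneqq h^4$ and $r\coloneqq h^2$, so that $k_0=q^h$. Fix vectors $g_1,\dots,g_q\in\F_2^{r\log q}$ any $r$ of which are linearly independent. For instance, write the vectors $(1,a,\dots,a^{r-1})$, $a\in\F_q$, in binary. After padding with fixed tidy columns, we may assume that the input consists of columns $x^u$ indexed by $u\in[q]^h$.

The algorithm performs one \emph{step} for each $u\in[q]^h$, in lexicographic order with the \emph{last} coordinate most significant. The \emph{$j$-epoch} of an index $v$ is the interval of steps $u$ with $(u_j,\dots,u_h)=(v_j,\dots,v_h)$. It contains step $v$. A \emph{$j$-line} is a set of $q$ indices that agree in all coordinates except the $j$-th. The members of a $j$-line have disjoint $j$-epochs, ordered by their $j$-th coordinates.

A block is \emph{known} once its three bits have been queried individually. A column is \emph{settled} if it has a known marked block or all of its blocks are known.

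\paragraph{Opening a line.}
A $j$-line $\Lambda$ is \emph{opened} at the start of the $j$-epoch of its first member, and it stays open from then on. Its \emph{roster} consists of the members whose columns are unsettled at that moment. We query the matrix $\sum_v g_{v_j}\otimes x^v_j$, where $v$ ranges over the roster. This takes $3r\log q$ parity queries. At any later time we can subtract the known terms and compute the \emph{residue}
\[
\res(\Lambda)\coloneqq\sum_{v\text{ on the roster, }x^v_j\text{ not known}} g_{v_j}\otimes x^v_j .
\]

\paragraph{Hits.}
Suppose that $\res(\Lambda)\neq0$. A non-zero entry of this matrix gives a bit position and a set of roster members, all with unknown level-$j$ blocks, whose bits in that position sum to $1$. Binary search on this set uses at most $\log q$ parity queries and finds a roster member $v$ for which $x^v_j$ is unknown and non-zero. We call this a \emph{hit} on $v$ at level $j$.

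\begin{algorithm}[ht]
\begin{algorithmic}[1]
\For{$u\in[q]^h$ in order}
  \State Open all lines that are due to be opened at step $u$
  \State If $x^u$ is unsettled, read it in full \label{line:sample}
  \While{some open line has a non-zero residue}
    \State Obtain a hit on some $v$ at some level $j$, and read $x^v_j$
    \If{$x^v$ was settled before this hit, or $x^v_j$ is not marked}
      \State Read $x^v$ in full
    \EndIf
  \EndWhile
\EndFor
\State Reject the columns that were read in full and are not tidy
\end{algorithmic}
\caption{searches $k_0$ columns for marks}\label{alg:search}
\end{algorithm}

The procedure is \cref{alg:search}. A column is settled after its first hit and entirely known after its second. So each column is hit at most twice, and the algorithm terminates. The column $x^u$ is settled by the end of step $u$. Consequently every column that is not rejected ends with a known marked block.

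\subsection{Step 2: Tidy columns are rarely read in full}

\begin{claim}\label{claim:late}
If $x^v$ is tidy with top $j$ and is read in full, then it is unsettled at the start of the $j$-epoch of $v$.
\end{claim}
\begin{proof}
Suppose that $x^v$ is settled at the start of this epoch. Step $v$ belongs to the epoch, so line~\ref{line:sample} does not read $x^v$. For $i<j$, the $i$-line through $v$ is opened at step $(1,\dots,1,v_{i+1},\dots,v_h)$, which also belongs to the epoch. Thus $v$ is not on its roster and is never hit at level $i$. It is never hit at a level $i>j$ either, since $x^v_i=0$. Finally, $x^v$ is settled exactly when $x^v_j$ is known. A hit at level $j$ therefore finds $x^v$ unsettled and $x^v_j$ marked, and causes no further reading. So $x^v$ is never read in full.
\end{proof}

\begin{claim}\label{claim:rare}
At most $2k_0/h$ tidy columns are read in full.
\end{claim}
\begin{proof}
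Fix a $j$-line $\Lambda$. Call a member $v$ \emph{costly} if $x^v$ is tidy with top $j$ and is read in full. Let $v$ be costly and not the first member of $\Lambda$. By \cref{claim:late}, $v$ is on the roster and $x^v_j$ is unknown at the start of the $j$-epoch of $v$. This block is known by the end of the epoch.

Let $W_v$ be the set of roster members whose level-$j$ block becomes known during this epoch. The residue of an open line is zero at the end of every step. In particular $\res(\Lambda)$ is zero just before the epoch and at its end, so
\[
\sum\nolimits_{w\in W_v}g_{w_j}\otimes x^w_j=0 .
\]
We have $v\in W_v$ and $x^v_j\neq0$. Looking at a bit position where $x^v_j$ is $1$, we get a non-trivial linear dependency among the vectors $g_{w_j}$, $w\in W_v$. Hence $|W_v|>r$.

The sets $W_v$ are disjoint because the epochs are. So $\Lambda$ has at most $1+q/r$ costly members. There are $hk_0/q$ lines, and the total is at most $hk_0(1/q+1/r)\leq2k_0/h$.
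\end{proof}

\subsection{Step 3: Counting queries}
\begin{proof}[Proof of \cref{lem:search}]
Opening all lines costs $(hk_0/q)\cdot3r\log q=12k_0(\log h)/h$ queries. There are at most $2k_0$ hits, and each costs at most $\log q+3$ queries, including the reading of its block. Each column is read in full at most once. By \cref{claim:rare}, these reads cost at most $3h(2k_0/h+t)$ queries. The total is $O(k_0\log h)+3ht$.
\end{proof}

\section{Total functions part I: the construction}\label{sec:construction}
This section defines the function of \cref{thm:main}. We prove its upper bound in \cref{sec:upper} and its lower bound in \cref{sec:lower}.
\MainTheorem*
The function has $h$ columns, which together form a vector in $X\coloneqq((\F_2^3)^h)^h$. We index blocks by pairs $(c,j)\in[h]^2$, where $c$ is the column and $j$ is the level. For $A\subseteq[h]^2$, let $X_A\subseteq X$ be the subspace of vectors that vanish outside the blocks in $A$. Set
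\[
\kappa\coloneqq40\log h,\qquad M\coloneqq16h^4,\qquad s\coloneqq10\log h .
\]

\subsection{Three ingredients}
We fix three objects once and for all. Each exists by a probabilistic argument, given in \cref{app:random}.

\paragraph{Keys.}
A \emph{key} is a map $K\colon[h]^2\to[3]$, which selects one bit in every block. Let $G_{K,A}\subseteq X_A$ be the span of the unit vectors of the bits that $K$ selects in the blocks of $A$. The \emph{support} of a linear functional on $X_A$ is the set of blocks on which it does not vanish identically. The support of a space of functionals is the union of the supports of its members. Such a space $C$ is \emph{spread} if every subspace $C'\subseteq C$ has a support of size at least $\kappa\dim C'$.

\begin{restatable}{lemma}{KeyLemma}\label{lem:keys}
There are keys $K_1,\dots,K_M$ with the following property. For every $A\subseteq[h]^2$ and every spread space $C$ of functionals on $X_A$, there is $i\in[M]$ such that no non-zero member of $C$ vanishes on $G_{K_i,A}$.
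\end{restatable}

A \emph{label} is a pair $\alpha=(i,j)\in[M]\times[h]$, encoded with $\log(Mh)=O(\log h)$ bits. For $c\in[h]$, it defines a subcube $S_{c,\alpha}$ of columns as follows:
\begin{itemize}[noitemsep]
\item the bits that $K_i$ selects in the blocks $(c,1),\dots,(c,j)$ are \emph{free};
\item the other two bits at level $j$ are $1$;
\item all remaining bits are $0$.
\end{itemize}
Every column in $S_{c,\alpha}$ is tidy with top $j$. Let $\pi_{c,\alpha}\colon\F_2^{3h}\to\F_2^{3h}$ be the affine map that sets the free bits to zero and flips the other two bits at level $j$. Then $\pi_{c,\alpha}(x)=0$ if and only if $x\in S_{c,\alpha}$.

\paragraph{Tests.}
A \emph{candidate} is a pair $\gamma\in[h]\times[h^2]$. Each candidate has a linear map $H_\gamma\colon\F_2^{3h}\to\F_2^s$. A column $x$ \emph{passes the test} $(\gamma,c,\alpha)$ if $H_\gamma(\pi_{c,\alpha}(x))=0$. A test costs $s$ parity queries, and all columns in $S_{c,\alpha}$ pass it.

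\begin{restatable}{lemma}{HashLemma}\label{lem:hash}
The maps $H_\gamma$ can be chosen so that the following holds. If a column $x$ is not tidy, then there are at most $3h$ candidates $\gamma$ such that $x$ passes $(\gamma,c,\alpha)$ for some $c$ and $\alpha$.
\end{restatable}

\paragraph{Addresses.}
The last ingredient is an affine disperser.
\begin{restatable}{lemma}{AddressLemma}\label{lem:address}
There is a map $a\colon\F_2^h\to[h^2]$ that takes all $h^2$ values on every affine subspace of dimension at least $h/2$.
\end{restatable}

\subsection{The function}
\begin{definition}\label{def:f}
An input to $f$ consists of \emph{columns} $x^1,\dots,x^h$, \emph{registers} $y^1,\dots,y^h\in\F_2^h$, and \emph{cells} $z^1,\dots,z^{h^2}$. Each cell $z^e$ is a list of $h$ labels $z^e_1,\dots,z^e_h$. The candidate $\gamma=(c,e)$ \emph{accepts} if
\begin{enumerate}[label=\textup{(\roman*)},noitemsep]
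\item $x^c=0$ and $a(y^c)=e$; and
\item for every $c'\neq c$, writing $z^e_{c'}=(i,j)$, the block $x^{c'}_j$ is marked and $x^{c'}$ passes the test $(\gamma,c',z^e_{c'})$.
\end{enumerate}
The value of $f$ is $1$ if some candidate accepts, and $0$ otherwise.
\end{definition}

Since $M$ and $h$ are powers of two, every bit string of the right length encodes a label. So $f$ is a total function on $O(h^3\log h)$ bits. Whether a given candidate accepts can be decided with $4h+h(\log(Mh)+3+s)=O(h\log h)$ parity queries.

\section{Total functions part II: many copies are easy}\label{sec:upper}

\begin{lemma}\label{lem:upper}
We have $\D(f^k)\leq k\cdot O(h\log h)$ for all $k\geq k_0$.
\end{lemma}
\begin{proof}
By splitting into batches, it suffices to solve at most $k_0$ instances with $O(k_0h\log h)$ queries.

\medskip\noindent\textbf{Phase 1: Searching for marks.}
Initially all instances are \emph{active}. For $c=1,\dots,h$, apply \cref{lem:search} to the $c$-th columns of the active instances, and deactivate each instance whose column is rejected. An instance has at most one rejected column, so this phase costs at most $h\cdot O(k_0\log h)+3hk_0$ queries. An instance that stays active has a marked block in every column. No candidate satisfies~(i) for it, and its value is $0$.

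\medskip\noindent\textbf{Phase 2: A tournament.}
We finish each deactivated instance separately with $O(h\log h)$ queries. Let $x^{c_0}$ be its rejected column. We know all of $x^{c_0}$, and it is not tidy. Read $y^{c_0}$. Let $\cL$ consist of the candidate $(c_0,a(y^{c_0}))$ and of all candidates $\gamma$ such that $x^{c_0}$ passes some test $(\gamma,c_0,\alpha)$. By \cref{lem:hash}, $|\cL|\leq3h+1$. Every accepting candidate $(c,e)$ is in $\cL$: this follows from~(i) if $c=c_0$ and from~(ii) otherwise.

While $\cL$ contains candidates $(c,e)$ and $(c',e')$ with $c\neq c'$, read the label $z^e_{c'}=(i,j)$ and the block $x^{c'}_j$. If the block is marked, then $(c',e')$ violates~(i). If not, then $(c,e)$ violates~(ii). In either case we delete a non-accepting candidate from $\cL$ at a cost of $O(\log h)$ queries.

Eventually all remaining candidates have the same first coordinate $c$. Only $(c,a(y^c))$ can still accept, so we read $y^c$ and check this one candidate.
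\end{proof}

\section{Total functions part III: one copy is hard}\label{sec:lower}
Set
\[
\lambda\coloneqq2\log h,\qquad\tau\coloneqq\frac{h}{2\lambda},\qquad d\coloneqq\left\lfloor\frac{h^2}{8\lambda^3\kappa}\right\rfloor=\Theta\!\left(\frac{h^2}{\log^4h}\right).
\]
This section proves the following bound, which together with \cref{lem:upper} gives \cref{thm:main}.
\begin{lemma}\label{lem:lower}
We have $\D(f)>d$.
\end{lemma}

\subsection{Plans, rank and load}
Fix a parity tree of depth at most $d$. We describe an adversary that answers its queries as if all registers and cells were zero. Let $\Sigma$ be the span of the queries made so far, restricted to $X$.

The adversary regards each column as either \emph{fresh} or \emph{spent}. All columns start out fresh. When column $c$ is spent, it receives a label $\alpha_c$, and this is never undone. The current \emph{plan} is the subcube
\[
P\coloneqq\{x\in X:\ x^c=0\text{ for all fresh }c,\text{ and }x^c\in S_{c,\alpha_c}\text{ for all spent }c\}.
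\]
A \emph{witness} is a point $x\in P$ such that the input $(x,0,0)$ agrees with all answers given so far. The plan is \emph{consistent} if it has a witness. The adversary answers each query according to some witness, which keeps the plan consistent.

Let $F\subseteq X$ be the span of the unit vectors of the free bits of $P$, so that $P$ is a coset of $F$. Let $\Sigma_F$ be the space of functionals in $\Sigma$ that vanish on $F$. These are the constraints that the free bits cannot absorb. The \emph{rank} of a set of blocks $A\subseteq[h]^2$ is
\[
\rho(A)\coloneqq\dim\big(\Sigma_F|_{X_A}\big).
\]
Equivalently, $\rho(A)$ is the dimension of the image of $X_A$ under the evaluation map $X\to\Sigma_F^*$. Hence $\rho$ is monotone and submodular, and $\rho(\emptyset)=0$. A new query raises $\dim\Sigma_F$ by at most $1$, and spending columns can only shrink $\Sigma_F$. Therefore:
\begin{equation}\label{eq:growth}
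\text{a query increases each $\rho(A)$ by at most $1$, and spending never increases $\rho(A)$.}
\end{equation}

\begin{definition}
For $\theta>0$, the \emph{$\theta$-load} of a set of blocks $E$ is
\[
\load_\theta(E)\coloneqq\min_{A\subseteq E}\big(\theta\rho(A)+|E\setminus A|\big).
\]
A set $A$ that attains the minimum is a \emph{$\theta$-core} of $E$.
\end{definition}

So $E$ has small load if it has small rank after a few of its blocks are discarded. The load is non-decreasing in $\theta$. We write $E_c\coloneqq\{c\}\times[h]$ for the blocks of column $c$, and $E_Z\coloneqq Z\times[h]$ for those of a set of columns $Z$.

\begin{claim}\label{claim:core}
Let $A$ be a $\theta$-core of $E$.
\begin{enumerate}[label=\textup{(\alph*)},noitemsep]
\item If $A_0\subseteq A$, then $|A\setminus A_0|\geq\theta(\rho(A)-\rho(A_0))$.
\item If $A\subseteq A_1\subseteq E$, then $|A_1\setminus A|\leq\theta(\rho(A_1)-\rho(A))$.
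\item If $E_c\subseteq E$ and $\load_\theta(E_c)<h$, then $A\cap E_c\neq\emptyset$.
\end{enumerate}
\end{claim}
\begin{proof}
Items (a) and (b) say that $A_0$ and $A_1$ do no better than $A$ in the minimum. For (c), let $A_c$ be a $\theta$-core of $E_c$. The hypothesis gives $|A_c|>\theta\rho(A_c)$. If $A$ were disjoint from $E_c$, then (b) and submodularity would give $|A_c|\leq\theta(\rho(A\cup A_c)-\rho(A))\leq\theta\rho(A_c)$.
\end{proof}

\subsection{Spending columns}
Columns of small load can be spent in such a way that their free bits absorb everything that their core could absorb.

\begin{lemma}\label{lem:spend}
Suppose that the plan is consistent. Let $Z$ be a set of fresh columns with $\load_\kappa(E_c)<h$ for all $c\in Z$, and let $A$ be a $\kappa$-core of $E_Z$. Then the columns in $Z$ can be spent so that the new plan is consistent and the new rank function $\rho'$ satisfies
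\[
\rho'(A')\leq\rho(A\cup A')-\rho(A)\qquad\text{for all }A'\subseteq[h]^2 .
\]
\end{lemma}
\begin{proof}
The space $C\coloneqq\Sigma_F|_{X_A}$ is spread. Indeed, let $C'\subseteq C$ be a subspace with support $A\setminus A_0$, where $A_0\subseteq A$. Restricting $C$ to $X_{A_0}$ sends $C'$ to zero, so $\dim C'\leq\rho(A)-\rho(A_0)$. By \cref{claim:core}(a), this is at most $|A\setminus A_0|/\kappa$.

Let $K_i$ be the key that \cref{lem:keys} provides for $A$ and $C$. By \cref{claim:core}(c), $A$ meets every column $c\in Z$. Let $j_c$ be the highest level with $(c,j_c)\in A$, and spend $c$ with the label $(i,j_c)$. Write $P'$ and $F'$ for the new values of $P$ and $F$. Then $F'\supseteq F+G_{K_i,A}$. Any $\sigma\in\Sigma_{F'}$ thus restricts to a member of $C$ that vanishes on $G_{K_i,A}$. By the choice of the key,
\begin{equation}\label{eq:absorb}
\text{every $\sigma\in\Sigma_{F'}$ vanishes on $X_A$.}
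\end{equation}

By \eqref{eq:absorb}, the space $\Sigma_{F'}|_{X_{A\cup A'}}$ lies in the kernel of the restriction map $\Sigma_F|_{X_{A\cup A'}}\to\Sigma_F|_{X_A}$. This map is onto, so its kernel has dimension $\rho(A\cup A')-\rho(A)$. This proves the bound on $\rho'(A')$.

For consistency, let $x$ be a witness for the old plan. Let $v\in X_A$ have $111$ in the blocks $(c,j_c)$, $c\in Z$, and zeros elsewhere. Then $x+v\in P'$. By \eqref{eq:absorb}, every functional in $\Sigma$ that vanishes on $F'$ also vanishes on $v$. By linear duality, there is $u\in F'$ with $\sigma(u)=\sigma(v)$ for all $\sigma\in\Sigma$. So $x+v+u$ is a witness for $P'$.
\end{proof}

\subsection{Cleaning}
The next lemma turns a bound on the joint load of every set of fresh columns into a bound on the load of each single column.

\begin{lemma}\label{lem:clean}
Let $\theta>\kappa$ and $R,B\geq0$. Suppose that the plan is consistent, that $\load_\kappa(E_c)<h$ for every fresh column $c$, and that
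\begin{equation}\label{eq:joint}
\load_\theta(E_Z)\leq R|Z|+\theta B\qquad\text{for every set $Z$ of fresh columns.}
\end{equation}
Then we can spend at most $\theta B/\tau$ columns, keeping the plan consistent, so that afterwards every fresh column $c$ has $\load_{\theta-\kappa}(E_c)\leq R+\tau$.
\end{lemma}
\begin{proof}
Choose a set $Z$ of fresh columns that maximises $\load_\theta(E_Z)-(R+\tau)|Z|$. Comparing with the empty set and using \eqref{eq:joint}, we get $|Z|\leq\theta B/\tau$. Let $A$ be a $\kappa$-core of $E_Z$, and spend $Z$ using \cref{lem:spend}. Below, $\rho$ and $\load$ refer to the state before this move, and $\rho'$ and $\load'$ to the state after it.

Fix a fresh column $c\notin Z$. The maximality of $Z$ gives
\begin{equation}\label{eq:marginal}
\load_\theta(E_Z\cup E_c)-\load_\theta(E_Z)\leq R+\tau .
\end{equation}
Let $A'$ be a $\theta$-core of $E_Z\cup E_c$, and put $\Delta\coloneqq\rho(A\cup A')-\rho(A)$. Submodularity gives $\rho(A\cap A')\leq\rho(A')-\Delta$. Applying \cref{claim:core}(b) to the $\kappa$-core $A$ and the set $A_1=A\cup(A'\cap E_Z)$ gives $|(A'\cap E_Z)\setminus A|\leq\kappa\Delta$. We now use $A\cap A'$ to bound the $\theta$-load of $E_Z$:
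\begin{align*}
\load_\theta(E_Z)&\leq\theta\rho(A\cap A')+|E_Z\setminus A'|+|(A'\cap E_Z)\setminus A|\\
&\leq\theta\rho(A')+|E_Z\setminus A'|-(\theta-\kappa)\Delta\\
&=\load_\theta(E_Z\cup E_c)-|E_c\setminus A'|-(\theta-\kappa)\Delta .
\end{align*}
Together with \eqref{eq:marginal}, this yields $(\theta-\kappa)\Delta+|E_c\setminus A'|\leq R+\tau$. By \cref{lem:spend}, $\rho'(A'\cap E_c)\leq\rho'(A')\leq\Delta$. Hence
\[
\load'_{\theta-\kappa}(E_c)\leq(\theta-\kappa)\rho'(A'\cap E_c)+|E_c\setminus A'|\leq R+\tau .\qedhere
\]
\end{proof}

\subsection{The schedule}

\begin{lemma}\label{lem:schedule}
The adversary can reach a leaf with a consistent plan in which at least $h/2$ columns are fresh and every fresh column $c$ has $\load_\kappa(E_c)\leq h/2$.
\end{lemma}
\begin{proof}
Let $\nu(t)$ be the number of ones in the binary expansion of $t$. For $t\leq d<h^2$ we have $\nu(t)\leq\lambda$. Put $\theta_t\coloneqq(\lambda+1-\nu(t))\kappa\geq\kappa$. In round $t$, the adversary answers the $t$-th query and then cleans once. We show that it can keep the plan consistent and ensure that at the end of round~$t$,
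\begin{equation}\label{eq:invariant}
\load_{\theta_t}(E_c)\leq\nu(t)\,\tau\qquad\text{for every fresh column }c .
\end{equation}
This implies $\load_\kappa(E_c)\leq\lambda\tau=h/2$. For $t=0$ the invariant holds because all ranks are zero.

Let $t\geq1$, and consider the moment just after the $t$-th answer. We check the hypotheses of \cref{lem:clean}. By the invariant for $t-1$ and by \eqref{eq:growth}, every fresh column has $\kappa$-load at most $h/2+\kappa<h$.

Let $B_t$ be the largest power of two that divides $t$, and let $t'\coloneqq t-B_t$. Then $\nu(t')=\nu(t)-1$ and $\theta_{t'}=\theta_t+\kappa$. Let $Z$ be a set of columns that are fresh now. They were also fresh at the end of round $t'$. Let $\rho_{t'}$ be the rank function at that time, and let $A_c$ be a $\theta_{t'}$-core of $E_c$ with respect to $\rho_{t'}$. By \eqref{eq:growth} and submodularity, the current rank of $\bigcup_{c\in Z}A_c$ is at most $B_t+\sum_{c\in Z}\rho_{t'}(A_c)$. The invariant for $t'$ now gives
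\[
\load_{\theta_{t'}}(E_Z)\leq\theta_{t'}B_t+\sum_{c\in Z}\big(\theta_{t'}\rho_{t'}(A_c)+|E_c\setminus A_c|\big)\leq\theta_{t'}B_t+\nu(t')\,\tau\,|Z| .
\]
So \cref{lem:clean} applies with $\theta=\theta_{t'}$, $R=\nu(t')\tau$ and $B=B_t$, and its conclusion is exactly \eqref{eq:invariant}.

It remains to count the spent columns. Round $t$ spends at most $\theta_{t'}B_t/\tau\leq2\lambda\kappa B_t/\tau$ of them. There are at most $\lambda$ powers of two up to $d$, and each such power $B$ equals $B_t$ for at most $d/B$ rounds. Hence $\sum_{t\leq d}B_t\leq\lambda d$. In total the adversary spends at most
\[
\frac{2\lambda\kappa\cdot\lambda d}{\tau}=\frac{4\lambda^3\kappa d}{h}\leq\frac h2
\]
columns.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of \cref{lem:lower}]
Take the leaf and the plan given by \cref{lem:schedule}. We exhibit a $0$-input and a $1$-input that both reach this leaf. By \cref{lem:spend}, we may still spend any set of fresh columns.

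\medskip\noindent\textbf{A $0$-input.}
Spend all fresh columns and take a witness $x$. The input $(x,0,0)$ reaches the leaf. None of its columns is zero, so no candidate accepts.

\medskip\noindent\textbf{A $1$-input.}
Return to the plan of \cref{lem:schedule}. Restrict the queries on the path to the register and cell bits, and apply Gaussian elimination. This gives a set of at most $d$ \emph{pivot} bits with the following property: every assignment to the non-pivot bits extends uniquely, and linearly, to an assignment $(y,z)$ on which all the restricted queries vanish. For any such $(y,z)$ and any witness $x$, the input $(x,y,z)$ reaches the leaf.

Since $d<h^2/4$ and at least $h/2$ columns are fresh, some fresh column $c$ has at most $h/2$ pivots in its register $y^c$. Since $d<h^2$, some cell $z^e$ contains no pivot. Spend all fresh columns other than $c$ and take a witness $x$. Then $x^c=0$, and $x^{c'}\in S_{c',\alpha_{c'}}$ for every $c'\neq c$.

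Set $z^e_{c'}\coloneqq\alpha_{c'}$ for all $c'\neq c$, and fix all other non-pivot bits outside $y^c$ arbitrarily. As the non-pivot bits of $y^c$ vary, the register $y^c$ ranges over an affine subspace of dimension at least $h/2$. By \cref{lem:address}, one of these choices has $a(y^c)=e$. On the resulting input, the candidate $(c,e)$ accepts.

Thus no parity tree of depth at most $d$ computes $f$.
\end{proof}

\MainCorollary*
\begin{proof}
\Cref{thm:main} gives $\log h=O(\log\D(f))$ and $h\log h=O(\D(f)^{1/2}\log^3h)$, which proves the first statement.

For the second, let $\chi\coloneqq(-1)^f$. A function computed by a parity tree of depth $t$ has at most $4^t$ non-zero Fourier coefficients, since each leaf contributes at most $2^t$. The function $\chi(x^1)\cdots\chi(x^k)$ has exactly $\spar(\chi)^k$ of them, and it is computed in depth $\D(f^k)$. So $\log\spar(\chi)\leq2\D(f^k)/k=O(h\log h)$. As $\spar(f)\leq\spar(\chi)+1$, we obtain $\D(f)/\log\spar(f)\geq\Omega(h/\log^5h)$. This is within a factor $O(\log^6h)$ of the upper bound on $\D(f^k)/k$.
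\end{proof}

\section{Two copies for the price of one}\label{sec:pair}
We now prove \cref{thm:pair}. The idea is that each copy supplies the address at which the answer to the other copy is stored.
\PairTheorem*
Identify $\ZO^m$ with the field $\F\coloneqq\F_{2^m}$, and fix $\omega\in\F\setminus\{0,1\}$. The function depends on a non-empty set $U\subseteq\F$, chosen below. An input consists of an element $x\in\F$ and two tables $T_1,T_2\colon\F\to\ZO$. The promise is that $x\in U$ and that, for some bit $b$,
\[
T_1(x+\omega u)=T_2(u+\omega x)=b\qquad\text{for all }u\in U .
\]
The value of $\PAIR$ is $b$.

To the entry $T_1(z)$ we associate the map $x\mapsto(z+x)/\omega$, and to the entry $T_2(z)$ the map $x\mapsto z+\omega x$. Each of these maps is a bijection of $\F$ with exactly one fixed point. The promise constrains an entry with map $\mu$ if and only if $\mu(x)\in U$.

\begin{claim}\label{claim:U}
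There is a set $U\subseteq\F$ with the following property. For every $\F_2$-subspace $V\subseteq\F$ with $|V|\geq m^6$ and every set $\Pi$ of at most $m$ of the maps above, some $x\in V\cap U$ has $\mu(x)\notin U$ for all $\mu\in\Pi$.
\end{claim}
\begin{proof}
Put each element of $\F$ into $U$ independently with probability $1/m$. Fix $V$ and $\Pi$. For each $x\in V$ that is not a fixed point of a map in $\Pi$, let $N(x)\coloneqq\{x\}\cup\{\mu(x):\mu\in\Pi\}$. Each of these sets has at most $m+1$ elements, and each element of $\F$ lies in at most $m+1$ of them. So we can greedily choose at least $(m^6-m)/(m+1)^2\geq m^4/2$ points $x$ whose sets $N(x)$ are pairwise disjoint.

Each chosen point has the required property with probability at least $(1/m)(1-1/m)^m\geq1/(4m)$, independently of the others. All of them fail with probability at most $\exp(-m^3/8)$. There are only $2^{O(m^2)}$ pairs $(V,\Pi)$, so a union bound completes the proof.
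\end{proof}

\begin{proof}[Proof of \cref{thm:pair}]
Let $U$ be as in \cref{claim:U}. Given two instances $(x,T_1,T_2)$ and $(x',T_1',T_2')$, query the $m$ bits of $z\coloneqq x+\omega x'$. These are parity queries, because multiplication by $\omega$ is $\F_2$-linear. Since $x'\in U$, the entry $T_1(z)$ is the value of the first instance. Since $x\in U$, the entry $T_2'(z)$ is the value of the second. Hence $\D(\PAIR^2)\leq m+2$.

Now take a tree of depth at most $m-6\log m$ for a single instance, and follow the path on which all answers are $0$. Apply Gaussian elimination to its queries, choosing pivots among the table entries whenever possible. We obtain at most $m$ pivot entries and a subspace $V\subseteq\F$ with $|V|\geq m^6$. For every $x\in V$ and every assignment to the non-pivot entries, some assignment to the pivot entries leads to the leaf.

By \cref{claim:U}, we can choose $x\in V\cap U$ so that the promise constrains none of the pivot entries. For either bit $b$, setting all non-pivot entries to $b$ then gives a valid input of value $b$ that reaches the leaf. So the tree errs.
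\end{proof}

\appendix
\section{Appendix: Omitted proofs of \texorpdfstring{\cref{sec:construction}}{Section 4}}\label{app:random}

\KeyLemma*
\begin{proof}
Fix $A$ and a spread space $C$. Note that $\dim C\leq3h^2$. The \emph{weight} of a functional is the size of its support. Every non-zero member of $C$ has weight at least $\kappa$.

We first show that for each $w\geq\kappa$, at most $(9/8)^w$ members of $C$ have weight at most $w$. This is the contraction argument of~\cite{Kar93,KPS24}. Put $\beta\coloneqq w/\kappa$ and start with $C'\coloneqq C$. While $\dim C'>2\beta$, choose a uniformly random block in the support of $C'$, and replace $C'$ by the subspace of its members that vanish on this block. Every iteration lowers the dimension.

Let $\sigma\in C'$ have weight at most $w$, and let $\delta\coloneqq\dim C'>2\beta$. The support of $C'$ has at least $\kappa\delta$ blocks. So $\sigma$ survives the next iteration with probability at least $1-\beta/\delta\geq\exp(-2\beta/\delta)$. By induction on the dimension, each $\sigma\in C$ of weight at most $w$ survives to the end with probability at least
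\[
\exp\Big(-2\beta\sum\nolimits_{\delta=1}^{3h^2}1/\delta\Big)\geq(9h^2)^{-2\beta}.
\]
The final space has at most $2^{2\beta}$ members. Hence the number of such $\sigma$ is at most $(18h^2)^{2w/\kappa}$. As $\kappa=40\log h$ and $h$ is large, this is at most $(9/8)^w$.

Now let $K$ be a uniformly random key. In each block of its support, a functional is non-zero on at least one of the three unit vectors. So a functional of weight $w$ vanishes on $G_{K,A}$ with probability at most $(2/3)^w$. The probability that some non-zero member of $C$ vanishes on $G_{K,A}$ is therefore at most
\[
\sum\nolimits_{w\geq\kappa}(9/8)^w(2/3)^w=4(3/4)^\kappa\leq1/2 .
\]
Choose $K_1,\dots,K_M$ independently. They all fail for a given pair $(A,C)$ with probability at most $2^{-M}$, and there are at most $2^{h^2}\cdot2^{9h^4}<2^M$ pairs.
\end{proof}

\HashLemma*
\begin{proof}
Choose the linear maps $H_\gamma$ independently and uniformly. Fix a column $x$ that is not tidy. Then $\pi_{c,\alpha}(x)\neq0$ for all $16h^6$ pairs $(c,\alpha)$. So for each candidate $\gamma$, independently, $x$ passes one of its tests with probability at most $16h^6\cdot2^{-s}=16h^{-4}$. There are $h^3$ candidates. The probability that this happens for at least $3h+1$ of them is at most $(16/h)^{3h+1}\leq2^{-(3h+1)}$. A union bound over the at most $2^{3h}$ columns $x$ completes the proof.
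\end{proof}

\AddressLemma*
\begin{proof}
It suffices to consider dimension exactly $h/2$. A uniformly random map misses a given value on a given affine subspace of this dimension with probability at most $\exp(-2^{h/2}/h^2)$. There are $2^{O(h^2)}$ choices of the value and the subspace.
\end{proof}

\end{document}
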